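\documentclass[reqno,11pt]{amsart}
\usepackage{amsfonts,amsmath,amssymb}
\usepackage[margin=1.3in]{geometry}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{defi}[theorem]{Definition}

\newcommand{\RR}{\mathbb R}
\newcommand{\cF}{\mathcal F}
\newcommand{\cN}{\mathcal N}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\de}{\delta}
\newcommand{\ep}{\varepsilon}
\newcommand{\si}{\sigma}
\newcommand{\ze}{\zeta}
\newcommand{\Om}{\Omega}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{The pointed bubble and the classification of rising plane bubbles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that for each Froude number $F>0$ exactly one long symmetric bubble rises steadily through an ideal liquid in a vertical two-dimensional channel. Its apex is a corner of 120 degrees for a single value $F=F_c$. Slower bubbles are rounded, faster ones are cusped, and the bubble is convex if and only if $F\leq F_c$. The three regimes had been predicted, on formal and numerical grounds, in the work of Garabedian and Vanden-Broeck.
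\end{abstract}

\maketitle

\section{Introduction}

A Taylor bubble is a long pocket of gas that rises with constant speed $U$ through a liquid confined by vertical walls~\cite{Du,DT}. In a plane channel of width~$d$, without viscosity or surface tension, the only parameter is the Froude number $F:=U/\sqrt{gd}$, where $g$ is gravity. Let us move with the bubble, let the $y$-axis point downwards and choose units in which $U=1$ and the walls are $x=\pm1$. If the gas fills the region $\{|x|<f(y)\}$, the stream function in the right half of the liquid satisfies
\begin{equation}\label{kin}
\Delta\psi=0\ \text{ in } D:=\{f(y)<x<1\}\,,\qquad \psi(f(y),y)=0\,,\qquad \psi(1,y)=1\,.
\end{equation}
With a suitable origin for~$y$, Bernoulli's law takes the form
\begin{equation}\label{bern}
|\nabla\psi|^2=\frac y{F^2}\quad\text{on }\Gamma:=\{(f(y),y):0<f(y)<1\}\,.
\end{equation}
By reflection, these equations also describe a jet falling from a straight nozzle and the steady late stage of a periodic Rayleigh--Taylor instability.

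\begin{defi}\label{D.bubble}
A \emph{bubble} with Froude number $F$ is a solution $(f,\psi)$ of \eqref{kin}--\eqref{bern} with the following properties. The function $f:\RR\to[0,1)$ is continuous, vanishes exactly on a half-line $(-\infty,y_0]$, is $C^1$ on $(y_0,\infty)$ and tends to~$1$ as $y\to\infty$. Moreover $0\leq\psi\leq1$, and $\psi$ and $\nabla\psi$ are continuous on~$\overline D$. The point $(0,y_0)$ is the \emph{apex}.
\end{defi}

The distinctive feature of this problem is that the equations do not determine the speed. In 1957 Birkhoff and Carter~\cite{BC} recast it as an integral equation and computed a solution with $F\approx0.23$. In the same year Garabedian~\cite{G1} argued that there should be a rounded bubble for every $F$ below a maximal value, which he placed near~$0.24$. Vanden-Broeck's computations~\cite{VB1} put the threshold near~$0.36$ instead, and showed cusped bubbles above it. Garabedian~\cite{G2} and Modi~\cite{Mo} then drew attention to bubbles with a corner of 120 degrees. Such a bubble was found numerically by Vanden-Broeck~\cite{VB2}, but only at the threshold, whose value is about $0.358$ (see also Daripa~\cite{Da}). These findings can be summarized as follows:

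\begin{conjecture}[Rising plane bubbles \cite{G1,G2,VB1,VB2}]\label{conj}
There is a bubble for every $F>0$. For some critical value $F_c$, its apex is rounded if $F<F_c$, is a corner of 120 degrees if $F=F_c$, and is a cusp if $F>F_c$.
\end{conjecture}

The closest rigorous work that we know of is of two kinds. Alt, Caffarelli and Friedman~\cite{ACF} developed a variational theory of jets with gravity that leave a nozzle tangentially, which is the counterpart of the cusped regime. On the other hand, the local theory of stagnation points~\cite{AFT,VW} determines which singular shapes are possible in related problems, but not for which parameters they occur. We are not aware of any proof that the pointed bubble exists, or that the transition takes place at a single speed.

In this paper we establish the conjecture, together with uniqueness and convexity. Let $\eta=0.914\ldots$ be the only root in $(\frac34,1)$ of
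\begin{equation}\label{eta}
\tan\frac{2\pi\eta}3=-\sqrt3\,\Big(1+\frac{2\eta}3\Big)\,.
\end{equation}
We write $A\asymp B$ when $A/B$ stays between two positive constants.

\begin{theorem}\label{mainthm}
For each $F>0$ there is exactly one bubble. Its profile $f$ is smooth and strictly increasing on $(y_0,\infty)$, and $f(y)$ is a continuous, nonincreasing function of~$F$. There is a number $F_c\in(0.337,0.399)$ such that, as $y\downarrow y_0$:
\begin{itemize}
\item[(i)] If $F<F_c$, then $y_0=0$ and $f(y)\sim\sqrt{2Ry}$ for some radius $R\in(0,\infty)$.
\item[(ii)] If $F=F_c$, then $y_0=0$ and $\sqrt3\,y-f(y)\asymp y^{1+\eta}$.
\item[(iii)] If $F>F_c$, then $y_0>0$ and $f(y)\sim c\,(y-y_0)^{3/2}$ for some $c>0$.
\end{itemize}
The region $\{|x|<f(y)\}$ is strictly convex if $F\leq F_c$, and is not convex if $F>F_c$.
\end{theorem}

In particular, rounded bubbles exist well beyond the value $0.24$. Since $\eta<1$, the curvature of the pointed bubble is unbounded near its corner. The theorem does not cover circular tubes, nor the selection of a speed by surface tension.

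The proof is built around the pointed bubble. Its construction resembles in part the strategy of Enciso, G\'omez-Serrano and Vergara~\cite{EGV} for the highest wave of the Whitham equation, which was later applied to the Burgers--Hilbert equation in~\cite{DG}. There one passes to a reduced equation that does not contain the speed, writes down explicit approximate solutions with the exact singularity, and corrects them by a fixed point argument in $L^\infty$ that also yields convexity. The speed is recovered at the end. From~\cite{EGV} we take the use of such approximate solutions, which here serve to bound $F_c$ and to control the linearization at the corner. In our case the unknown is the angle $\be$ between $\Gamma$ and the vertical, and the reduced equation, which is of Nekrasov type, is
\begin{equation}\label{reduced}
\be=K\Big(\frac{J\cos\be}u\Big)\,,\qquad u(t)=\nu+3\int_{-\infty}^tJ\cos\be\,d\tau\,,\qquad J(t):=\frac{e^{2t}}{1+e^{2t}}\,.
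\end{equation}
Here $K$ is the convolution operator~\eqref{K}, the apex lies at $t=-\infty$, and the constant $\nu\geq0$ vanishes when the apex is a stagnation point.

Three obstacles have to be dealt with. The first is that the right-hand side of~\eqref{reduced} is not monotone in~$\be$, because $\cos\be$ appears in both the numerator and the denominator. We treat the numerator implicitly and the denominator explicitly. The resulting map preserves order and, because $\log J$ is concave, it also preserves the convexity of the profile. These two properties do the job that computer-assisted bounds on operator norms do in~\cite{EGV}, so every estimate below can be checked by hand.

The second is that the pointed bubble and all the rounded ones solve the same equation, with $\nu=0$, so that $\nu$ cannot serve as a parameter for them. We single out the pointed bubble by the constraint $\be\leq\pi/3$. The rounded ones come from a modified equation in which both $F$ and convexity are imposed, and the pointed bubble is then used to show that the modification is inactive when $F<F_c$.

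The third is that uniqueness must be proved without knowing the shape of the apex or the rate at which the liquid film becomes thin. For this we use a version of the classical comparison method of Lavrentiev, Gilbarg and Serrin~\cite{Gi,Se}. It also turns the defect of an approximate solution into a bound for~$F_c$.

For context, the convexity of the extreme Stokes wave was obtained by Plotnikov and Toland~\cite{PT} through analytic continuation and a differential equation in the complex plane. Our argument is more elementary because the liquid lies above the gas. This is why \eqref{reduced} contains the decreasing function $\cos\be$ where Nekrasov's equation has an increasing one.

Section~\ref{S.kernel} collects the properties of $K$ that we need. In Section~\ref{S.approx} we relate the reduced equation to bubbles and introduce the approximate solutions. The pointed bubble is constructed in Section~\ref{S.pointed}, and its behavior at the corner is obtained from the linearized equation in Section~\ref{S.linear}. Section~\ref{S.convex} treats the other bubbles and completes the proof of Theorem~\ref{mainthm}. The conformal mapping argument is left for Appendix~\ref{S.app}.

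\section{Some technical lemmas about the kernel}\label{S.kernel}

In this section we prove a maximum principle for $K$ and use it to solve the first equation in~\eqref{reduced} when $u$ is given. Throughout, $C(\RR)$ carries the topology of locally uniform convergence. We use the Schauder--Tychonoff theorem in the following form: a continuous map from a nonempty closed convex subset of $C(\RR)$ into a compact subset of that set has a fixed point. We also use freely the maximum principle for bounded harmonic functions on open subsets of a strip.

Let us set
\begin{equation}\label{K}
Kp:=k*p\,,\qquad k(t):=\frac1\pi\log\coth\frac{|t|}2\,,\qquad \langle h\rangle:=\frac1\pi\int_\RR\frac{h(t)}{\cosh t}\,dt\,.
\end{equation}
The kernel is positive, even and integrable, and $k(t)\sim\frac2\pi e^{-|t|}$ at infinity. Its Fourier transform is $\tanh(\pi\xi/2)/\xi$, so $K1=\pi/2$.

We call $p\in C(\RR)$ \emph{admissible} if $p\geq0$ and $Kp$ is bounded. As $k\geq k(1)$ on $[-1,1]$, such a function satisfies
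\begin{equation}\label{uloc}
\int_t^{t+1}p\,d\tau\leq\frac{\|Kp\|_{L^\infty}}{k(1)}\qquad\text{for all }t\,.
\end{equation}
When $Kp\leq\pi/2$, the right-hand side is at most $C_0:=\pi/(2k(1))$. We write $\ze=t+is$ for the points of the strip $\Sigma:=\{0<s<\pi/2\}$.

\begin{lemma}\label{L.ext}
Let $p$ be admissible, let $\si$ be its primitive with $\langle\si\rangle=0$, and set
\[
\Om(\ze):=\frac1\pi\int_\RR\frac{\si(\tau)\,d\tau}{\cosh(\ze-\tau)}\,,\qquad B:=\im\Om\,.
\]
\begin{itemize}
\item[(a)] $\Om$ is holomorphic for $|s|<\pi/2$ and real for $s=0$, with $\Om(0)=0$. Both $\Om$ and $\partial_sB$ are continuous on $\overline\Sigma$, where $0\leq B\leq Kp(t)$. For $s=\pi/2$ one has $\Om=\si+iKp$ and $\partial_sB=p$.
\item[(b)] The differences $\re\Om(t+is)-\si(t)$ and $\frac2\pi K\si-\si$ are bounded in terms of $\|Kp\|_{L^\infty}$, and $(K\si)'=Kp$. If $Kp\leq\pi/2$, then $\si(t)\geq t-C$ for $t\leq0$, with an absolute constant~$C$.
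\item[(c)] If $p\to p_-\in\RR$ as $t\to-\infty$, then $Kp\to\frac\pi2p_-$. If in addition $\si(t)-p_-t\to c\in\RR$, then $\Om(\ze)-p_-\ze\to c$ uniformly in~$s$.
\end{itemize}
\end{lemma}

\begin{proof}
By~\eqref{uloc}, $|\si(t)-\si(\tau)|\leq C(1+|t-\tau|)$, and hence $|\si(t)|\leq C(1+|t|)$. The Poisson kernel
\[
P_s(t):=\frac1\pi\re\frac1{\cosh(t+is)}=\frac1\pi\,\frac{\cosh t\,\cos s}{\cosh^2t-\sin^2s}
\]
is positive and even, has integral~$1$, is at most $Ce^{-|t|}$ for $|t|\geq1$, and concentrates at the origin as $s\to\pi/2$. Moreover, $\int_0^{\pi/2}P_s\,ds=k$. We have
\[
\re\Om=P_s*\si\,,\qquad \partial_sB=P_s*p\,,\qquad B=\int_0^sP_{s'}*p\,ds'\,,
\]
and these formulas give (a), (c) and the first sentence of~(b). The last assertion of (b) follows from $(\frac2\pi K\si)'\leq1$.
\end{proof}

\begin{lemma}\label{L.max}
Let $p_1,p_2$ be admissible. If $p_1\leq p_2$ on the set $\{Kp_1>Kp_2\}$, then $Kp_1\leq Kp_2$ everywhere.
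\end{lemma}

\begin{proof}
Let $B_1,B_2$ be as in Lemma~\ref{L.ext} and $H:=\cosh\frac t4\cos\frac{\pi-s}4$. This function is harmonic and tends to infinity with~$|t|$, and $H>0$ and $\partial_sH>0$ on~$\overline\Sigma$. Let $\ep>0$. If $B_1-B_2-\ep H$ were positive somewhere, it would have a positive maximum at a point with $s=\pi/2$. There $Kp_1>Kp_2$ and $p_1-p_2\geq\ep\,\partial_sH>0$, against the hypothesis. Now let $\ep\to0$.
\end{proof}

\begin{lemma}\label{L.S}
For each positive $a\in C(\RR)$ there is a unique continuous function $\be=S(a)$ with values in $[0,\pi/2]$ such that $\be=K(a\cos\be)$. It satisfies $0<\be<\pi/2$. The map $S$ is continuous and commutes with translations. If $a_1\leq a_2$ then $S(a_1)\leq S(a_2)$, and if $a_1<a_2$ everywhere then $S(a_1)<S(a_2)$ everywhere.
\end{lemma}

\begin{proof}
Let $\be_1,\be_2$ be solutions for $a_1\leq a_2$. Then $a_1\cos\be_1\leq a_2\cos\be_2$ on $\{\be_1>\be_2\}$, so $\be_1\leq\be_2$ by Lemma~\ref{L.max}. This gives monotonicity and uniqueness, and therefore translation invariance.

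If $a$ is bounded, the Schauder--Tychonoff theorem gives a fixed point of the map $\be\mapsto K(a\cos\min\{\be,\frac\pi2\})$ in the set $\{0\leq\be\leq\frac\pi2\sup a\}$. Lemma~\ref{L.max} with $p_2=1$ shows that $\be\leq\pi/2$, so $\be$ is a solution.

Next, suppose that $a_n\to a$ in $C(\RR)$ and that $\be_n$ are solutions for~$a_n$. The functions $a_n\cos\be_n$ are locally uniformly bounded and satisfy~\eqref{uloc} with the constant~$C_0$. Since $k$ is integrable and decays exponentially, the $\be_n$ are equicontinuous on compact sets and each of their limit points is a solution for~$a$. This proves existence in general (take $a_n=\min\{a,n\}$) and the continuity of~$S$.

Let $B$ be associated with $p=a\cos\be$. The maximum principle gives $B\leq s$. If $\be(t_0)=\pi/2$, equality holds at $t_0+i\pi/2$, so $p(t_0)=\partial_sB\geq1$, whereas $p(t_0)=0$. Hence $\be<\pi/2$, and then $p>0$ and $\be>0$. Finally, let $a_1<a_2$. Then $B_1\leq B_2$, so at a point where $\be_1=\be_2$ we would have $(a_2-a_1)\cos\be_1=\partial_s(B_2-B_1)\leq0$, which is false.
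\end{proof}

\section{Approximate solutions}\label{S.approx}

Here we show that solutions of the reduced equation are bubbles, and we estimate the defect of some explicit approximate solutions. To handle both at once, we consider configurations that need not satisfy Bernoulli's law.

By a \emph{flow} we mean a pair $(f,\psi)$ of the following kind, for some $-\infty<y_0<y_1\leq\infty$. The function $f$ is continuous, equals $0$ for $y\leq y_0$ and $1$ for $y\geq y_1$, and is $C^1$ with values in $(0,1)$ in between. The function $\psi$ takes values in $[0,1]$, is continuous together with its gradient on $\overline D\cap\{y<y_1\}$, and satisfies~\eqref{kin} there.

For a positive function $u$ we set
\begin{equation}\label{Fu}
\cF(u):=\big(\pi^{-1}\exp\langle\log u\rangle\big)^{1/2}\,.
\end{equation}
This quantity is strictly increasing in~$u$. The next lemma is proved in Appendix~\ref{S.app}.

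\begin{lemma}\label{L.flow}
Let $u\in C^1(\RR)$ be positive. Assume that $p:=u'/(3u)$ is positive and admissible, that $\be:=Kp<\pi/2$, and that $u$ or $p$ tends to $0$ as $t\to-\infty$. Put
\[
q:=e^\si=\Big(\frac u{\pi\cF(u)^2}\Big)^{1/3}\,,\qquad y_0:=\cF(u)^2\,q(-\infty)^2\,.
\]
Then there is a flow whose free boundary $\Gamma$ is the curve
\begin{equation}\label{curve}
x(t)=\frac2\pi\int_{-\infty}^t\frac{J\sin\be}q\,d\tau\,,\qquad y(t)=y_0+\frac2\pi\int_{-\infty}^t\frac{J\cos\be}q\,d\tau\,,
\end{equation}
on which $|\nabla\psi|=q$ and $f'=\tan\be$. In terms of $z:=y-ix$ and $\ze\in\Sigma$, it is given by
\begin{equation}\label{wz}
\psi=-\im w\,,\qquad w=\frac1\pi\log(1-e^{2\ze})\,,\qquad \frac{dw}{dz}=e^{\Om(\ze)}\,.
\end{equation}
If $u$ is bounded then $y_1=\infty$, and if $u$ is unbounded then $f(y)\to1$ as $y\to y_1$.
\end{lemma}

We define the \emph{defect} of such a function $u$ as $\rho:=u'/(3J\cos\be)$. By~\eqref{curve}, along $\Gamma$ one has
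\begin{equation}\label{defect}
\frac{d(q^2)}{dy}=\frac{\pi\,(q^3)'}{3J\cos\be}=\frac\rho{\cF(u)^2}\,.
\end{equation}

\begin{prop}\label{P.reduced}
Let $\nu\geq0$ and let $\be:\RR\to(0,\pi/2)$ be a continuous solution of~\eqref{reduced}. Then the flow associated with $u$ is a bubble with Froude number $F=\cF(u)$. Its profile is smooth and strictly increasing on $(y_0,\infty)$, and $y_0=0$ if and only if $\nu=0$.
\end{prop}

\begin{proof}
Lemma~\ref{L.flow} applies with $p=J\cos\be/u$, and $\rho=1$. By~\eqref{defect} and the choice of $y_0$, we have $q^2=y/F^2$ on~$\Gamma$. If $u$ were bounded, $y$ would be bounded on $\Gamma$ although $y_1=\infty$. Hence $u$ is unbounded, so $y_1=\infty$ and $f\to1$.

The function $k(t)+\frac1\pi\log|t|$ is smooth and the derivatives of $k$ decay exponentially. Thus $Kp$ is locally H\"older continuous, and $Kp\in C^{n+1,\al}_{\rm loc}$ whenever $p\in C^{n,\al}_{\rm loc}$ with $0<\al<1$. By induction $\be$ is smooth, and so is~$f$.
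\end{proof}

The flow around an infinite wedge of 120 degrees corresponds to $u=e^{2t}$ and $\be=\pi/3$. Our approximate solutions agree with it to leading order at the apex.

\begin{defi}\label{D.approx}
For $m\in\{1,2\}$ and $b>0$, let $\al:=\arctan(be^t)$ and
\[
u_{m,b}:=e^{2t}\cos^m\al\,,\qquad \be_{m,b}:=\frac{\pi-m\al}3\,.
\]
\end{defi}

\begin{lemma}\label{L.approx}
The function $u_{m,b}$ satisfies the hypotheses of Lemma~\ref{L.flow}, with $\be=\be_{m,b}$ and $\pi\cF(u_{m,b})^2=(1+b)^{-m}$. Its defect $\rho_{m,b}$ has the following properties:
\[
\rho_{2,1}\ \text{is decreasing}\,,\qquad \rho_{2,1/\sqrt5}\leq\frac43\,,\qquad \rho_{1,1}\geq1\,.
\]
\end{lemma}

\begin{proof}
The function $p=\frac13(2-m\sin^2\al)$ is positive and bounded. The holomorphic function $\frac13[2\ze-m\log(1+be^\ze)]$ is real for $s=0$, grows at most linearly in $|s|\leq\pi/2$, and equals $\frac13\log u_{m,b}+i\be_{m,b}$ for $s=\pi/2$. By the Phragm\'en--Lindel\"of principle it coincides with $\Om+\frac13\langle\log u_{m,b}\rangle$. This gives $Kp=\be_{m,b}$ and, on taking $\ze=0$, the value of~$\cF$. Therefore
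\[
\rho_{m,b}=\frac{(1+b^{-2}\tan^2\al)\,(2-m\sin^2\al)\cos^m\al}{3\cos\be_{m,b}}\,.
\]
In particular $\rho_{2,1}=2\cos^2\al/(3\cos\be_{2,1})$, which is decreasing.

For $m=2$ and $b^2=1/5$, the numerator equals $2(1+\sin\al\sin3\al)\leq2(1+\sin\al)$. Let $c:=\cos(\be_{2,b}/2)\in(\sqrt3/2,1)$. Then $\sin\al=4c^3-3c$, and the second property follows from
\[
2\cos\be_{2,b}-1-\sin\al=(1-c)(4c^2-3)\geq0\,.
\]

For $m=b=1$, the numerator $\sec\al+\cos\al$ is convex and the denominator $3\cos\frac{\pi-\al}3$ is concave for $0<\al<\pi/2$. At $\al=\pi/4$ both have the value $3/\sqrt2$ and the slope $1/\sqrt2$, so their quotient is at least~$1$.
\end{proof}

\section{The pointed bubble}\label{S.pointed}

We now solve the reduced equation with $\nu=0$ and $\be\leq\pi/3$. We start with the comparison principle, which is needed to see that the iteration has only one limit.

\begin{lemma}\label{L.comp}
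Let $(f_1,\psi_1)$ and $(f_2,\psi_2)$ be flows such that $f_1<1$ everywhere and $f_2(y)\to1$ as $y\to\infty$. Assume that, for some $\lambda>0$,
\[
|\nabla\psi_1|^2\leq\lambda y\ \text{ on }\Gamma_1\,,\qquad |\nabla\psi_2|^2\geq\lambda y\ \text{ on }\Gamma_2\,.
\]
Then $f_1\leq f_2$, and $\psi_1\geq\psi_2$ in $D_2$. In particular, this holds for two bubbles with Froude numbers $F_1\geq F_2$.
\end{lemma}

\begin{proof}
A function on $\RR$ has at most countably many local maximum values. Take $\ep\in(0,1)$ that is not such a value for~$f_1$, and let
\[
I:=\{h\geq0:\ f_1(y-h)\leq f_2(y)+\ep\ \text{ for all }y\}\,.
\]
This set is closed, and it contains all large $h$ because $f_2\to1$. For $h\in I$, the maximum principle gives
\begin{equation}\label{shift}
\tilde\psi(x,y):=\psi_1(x+\ep,y-h)\geq\psi_2(x,y)\quad\text{in }D_2\cap\{x<1-\ep\}\,,
\end{equation}
since at each boundary point of this set either $\psi_2=0$ or $\tilde\psi=1$.

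Suppose that $h:=\min I$ is positive. For $0<h_n\uparrow h$ there are points $\xi_n$ with $f_1(\xi_n-h_n)>f_2(\xi_n)+\ep$. They are bounded below because $f_1(\xi_n-h_n)>0$, and above because $f_2(\xi_n)<1-\ep$. At a limit point $y_*$ we have $f_1(y_*-h)=f_2(y_*)+\ep$. The point $P:=(f_2(y_*),y_*)$ then lies in $\{x<1-\ep\}$ and on the translate of~$\Gamma_1$. Both $\tilde\psi$ and $\psi_2$ vanish at~$P$, so \eqref{shift} yields
\[
\partial_x\tilde\psi(P)\geq\partial_x\psi_2(P)\geq0\,.
\]

The function $f_2$ cannot vanish in a neighborhood of~$y_*$, for then $\ep$ would be a local maximum value of~$f_1$. So $P$ lies on $\Gamma_2$ or is its apex. In the first case the two curves are tangent at~$P$ and both gradients are normal to them. In the second case $\partial_y\psi_2(P)=0$, since $\psi_2$ vanishes on the axis. Either way $|\nabla\tilde\psi(P)|\geq|\nabla\psi_2(P)|$. This implies $\lambda(y_*-h)\geq\lambda y_*$, a contradiction. Hence $0\in I$, and it remains to let $\ep\to0$.
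\end{proof}

For a continuous function $\be:\RR\to[0,\pi/2)$ we define
\[
u_\be(t):=3\int_{-\infty}^tJ\cos\be\,d\tau\,,\qquad G\be:=S(J/u_\be)\,.
\]
The fixed points of $G$ are the solutions of~\eqref{reduced} with $\nu=0$. We work in the set
\[
\cX:=\{\be\in C(\RR):\ 0\leq\be\leq\pi/3\}\,.
\]

\begin{lemma}\label{L.G}
The map $G$ has the following properties:
\begin{itemize}
\item[(a)] If $\be_1\leq\be_2$, then $G\be_1\leq G\be_2$.
\item[(b)] If $\be$ is nonincreasing, then $G\be$ is strictly decreasing.
\item[(c)] $J/u_\be\leq4/3$ for $\be\in\cX$, and $G$ maps $\cX$ continuously into a compact subset of~$\cX$.
\item[(d)] If $\be=G\be$ is nonincreasing, then $\be(-\infty)$ is $\pi/3$ or $\pi/2$. In the first case, the associated bubble satisfies $\psi(x,0)\sim x^{3/2}/(3F)$ as $x\downarrow0$.
\end{itemize}
\end{lemma}

\begin{proof}
Part (a) follows from Lemma~\ref{L.S}, as $u_{\be_1}\geq u_{\be_2}$. Next, we write
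\begin{equation}\label{v}
\frac{u_\be(t)}{J(t)}=3\int_0^\infty e^{-2\tau}\,\frac{1+e^{2t}}{1+e^{2t-2\tau}}\,\cos\be(t-\tau)\,d\tau\,.
\end{equation}
The fraction in the integrand is strictly increasing in $t$ and lies between $1$ and $1+e^{2t}$. If $\be$ is nonincreasing, $J/u_\be$ is therefore strictly decreasing. Comparing it with its translates by means of Lemma~\ref{L.S} gives~(b).

If $\be\in\cX$, then \eqref{v} shows that $J/u_\be\leq4/3$, so $G\be\leq S(4/3)=\pi/3$. The functions $G\be$ are equicontinuous, because they are of the form $Kp$ with $0\leq p\leq4/3$. The continuity of $G$ follows from that of~$S$. This proves~(c).

For (d), suppose that $\ell:=\be(-\infty)<\pi/2$. As $t\to-\infty$ we have $u_\be\sim\frac32e^{2t}\cos\ell$, so $p=J\cos\be/u_\be\to2/3$. Lemma~\ref{L.ext}(c) shows that $\ell=\pi/3$ and that
\[
e^{\Om(\ze)}\sim\Big(\frac3{4\pi F^2}\Big)^{1/3}e^{2\ze/3}
\]
uniformly in~$s$. Since $-w\sim e^{2\ze}/\pi$, equation~\eqref{wz} becomes $dw/dz\sim(-3w/(4F^2))^{1/3}$. Integrating, we find $-w\sim\frac{\sqrt2}{3F}(-z)^{3/2}$ near the apex. The claim follows by taking imaginary parts at $-z=ix$.
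\end{proof}

\begin{prop}\label{P.pointed}
The map $G$ has exactly one fixed point $\be_c$ in~$\cX$. It is strictly decreasing, and every $\be\in\cX$ with $\be\leq G\be$ satisfies $\be\leq\be_c$. Moreover,
\begin{equation}\label{weighted}
0<\frac\pi3-\be_c(t)\leq\frac23\arctan e^t\,.
\end{equation}
\end{prop}

\begin{proof}
By Lemma~\ref{L.G}, the iterates of the constants $0$ and $\pi/3$ converge monotonically, and in $C(\RR)$, to fixed points $\be^-\leq\be^+$. These are nonincreasing, hence strictly decreasing, and they tend to $\pi/3$ at~$-\infty$.

Let $F^\pm$ and $\psi^\pm$ belong to the corresponding bubbles. From $u_{\be^-}\geq u_{\be^+}$ we get $F^-\geq F^+$, so $\psi^-\geq\psi^+$ by Lemma~\ref{L.comp}. Lemma~\ref{L.G}(d) then forces $F^-\leq F^+$. Thus $F^-=F^+$, so $u_{\be^-}=u_{\be^+}$ and $\be^-=\be^+=:\be_c$.

By monotonicity, $G^n\be\to\be_c$ for every $\be\in\cX$. Hence there is no other fixed point in~$\cX$, and $\be\leq G\be$ implies $\be\leq G^n\be\to\be_c$.

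Finally, let $\be=\be_{2,1}$, $u=u_{2,1}$ and $\rho=\rho_{2,1}$. As $\rho$ is decreasing, $u=3\int_{-\infty}^t\rho J\cos\be\,d\tau\geq\rho\,u_\be$. By the definition of the defect, $\be=S(\rho J/u)$, so $\be\leq G\be$. Hence $\be_{2,1}\leq\be_c$, which gives~\eqref{weighted}.
\end{proof}

We can now define the critical Froude number as
\[
F_c:=\cF(u_{\be_c})\,.
\]
Propositions~\ref{P.reduced} and~\ref{P.pointed} show that for $F=F_c$ there is a strictly convex bubble with a corner of 120 degrees.

\section{Analysis of the linearized equation}\label{S.linear}

The bound~\eqref{weighted} supplied by the approximate solution makes the nonlinear terms near the corner $O(e^{2t})$. This is small enough to read off the true size of $\de:=\pi/3-\be_c$ from the linearized equation.

For a function $H$ on $\overline\Sigma$ with trace $h$ on $\{s=\pi/2\}$, the linearized operator is
\[
\cN H:=\partial_sH\big|_{s=\pi/2}+\frac2{\sqrt3}(h-Th)\,,\qquad Th(t):=2\int_0^\infty e^{-2\tau}h(t-\tau)\,d\tau\,.
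\]
The operator $T$ has a positive kernel and norm $1$ on~$L^\infty$, which leads to a maximum principle:

\begin{lemma}\label{L.N}
Let $H$ be harmonic in $\Sigma\cap\{t<t_0\}$, with $H$ and $\partial_sH$ continuous up to the boundary and $H\to0$ uniformly as $t\to-\infty$. If $H\leq0$ for $s=0$ and for $t=t_0$, and $\cN H\leq0$ for $t<t_0$, then $H\leq0$.
\end{lemma}

\begin{proof}
Otherwise $H$ has a positive maximum at a point with $s=\pi/2$ and $t<t_0$. There $\partial_sH\geq0$, and $h>Th$ because $h(-\infty)=0$. Hence $\cN H>0$ at that point, a contradiction.
\end{proof}

\begin{prop}\label{P.eta}
The pointed bubble satisfies $\sqrt3-f'(y)\asymp y^\eta$ as $y\downarrow0$.
\end{prop}

\begin{proof}
Write $\be=\be_c$ and $p=J\cos\be/u_\be$, and let $E:=\frac23s-B$ with $B$ as in Lemma~\ref{L.ext}. This harmonic function has trace $\de>0$, satisfies $0\leq E\leq\frac23s$ and tends to $0$ uniformly as $t\to-\infty$. We claim that
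\begin{equation}\label{NE}
0\leq\cN E=\frac23-p+\frac2{\sqrt3}(\de-T\de)\leq Ce^{2t}\qquad\text{for }t\leq0\,.
\end{equation}
By~\eqref{v},
\begin{equation}\label{pT}
\frac1{1+e^{2t}}\,\frac{2\cos\be}{3\,T(\cos\be)}\leq p\leq\frac{2\cos\be}{3\,T(\cos\be)}\,.
\end{equation}
Since $\be$ is decreasing and at most $\pi/3$, we have $T(\cos\be)\geq\frac12$ and
\[
0\leq\cos\be-T(\cos\be)\leq\tfrac{\sqrt3}2(\de-T\de)\,.
\]
This gives the lower bound in~\eqref{NE}. For the upper bound, \eqref{weighted} shows that $\de=O(e^t)$ and $\cos\be=\frac12(1+\sqrt3\,\de)+O(e^{2t})$, and it suffices to insert this in~\eqref{pT}.

The harmonic functions $E_\mu:=e^{\mu t}\sin\mu s$ satisfy
\[
\cN E_\mu=\mu\Big(\cos\frac{\pi\mu}2+\frac2{\sqrt3\,(2+\mu)}\sin\frac{\pi\mu}2\Big)e^{\mu t}\,.
\]
The coefficient is negative for $\mu=3/2$, and by~\eqref{eta} it vanishes for $\mu_0:=4\eta/3\in(1,\frac43)$.

By Hopf's lemma, $E\geq cE_{\mu_0}$ on $\{t=0\}$ for some $c>0$. Lemma~\ref{L.N} and~\eqref{NE} extend this inequality to $t\leq0$. In the other direction, choose $t_0<0$ so that $E_{\mu_0}-E_{3/2}\geq c's$ on $\{t=t_0\}$ for some $c'>0$. If $M$ is large, Lemma~\ref{L.N} applies to $E-M(E_{\mu_0}-E_{3/2})$. We conclude that $\de\asymp e^{\mu_0t}$ as $t\to-\infty$. Since $y=F_c^2q^2\asymp e^{4t/3}$ and $f'=\tan(\pi/3-\de)$, the proposition follows.
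\end{proof}

\section{Convexity and classification}\label{S.convex}

It remains to construct the bubbles with $F\neq F_c$. In each case we set up a fixed point problem with $F$ prescribed, and use Proposition~\ref{P.pointed} to exclude fixed points that are not of the desired kind.

\begin{prop}\label{P.round}
For $0<F<F_c$, the map $G$ has a strictly decreasing fixed point $\be$ with $\cF(u_\be)=F$ and $\be(-\infty)=\pi/2$.
\end{prop}

\begin{proof}
Let $j:=J'/J=2/(1+e^{2t})$. Let $\cY$ be the set of $\si\in C(\RR)$ such that
\[
3\si-\log J\ \text{ is nondecreasing}\,,\qquad\langle\si\rangle=0\,,\qquad\si(t+1)-\si(t)\leq C_0+1\ \text{ for all }t\,.
\]
Its elements are increasing and satisfy $|\si(t)|\leq C(1+|t|)$ with a fixed constant. The set $\cY$ is closed and convex, and it contains $\frac13(\log J-\langle\log J\rangle)$. Given $\si\in\cY$, put
\[
u:=\pi F^2e^{3\si}\,,\qquad\be:=S(J/u)\,,\qquad p:=J\cos\be/u\,,
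\]
and let $\Phi\si$ be the primitive of $\max\{p,j/3\}$ with $\langle\Phi\si\rangle=0$. By~\eqref{uloc}, $\Phi$ maps $\cY$ into itself. It is continuous by Lemma~\ref{L.S}, and the derivatives of the functions $\Phi\si$ are locally uniformly bounded. So $\Phi$ has a fixed point.

At this fixed point $\cF(u)=F$. The function $v:=u/J$ is nondecreasing, so $u(-\infty)=0$ and $\be$ is nonincreasing. Furthermore,
\begin{equation}\label{modified}
u'=\max\{3J\cos\be,\,ju\}\,,\qquad\text{that is,}\qquad v'=\max\{3\cos\be-jv,\,0\}\,.
\end{equation}
In particular $u\geq u_\be$, and therefore $\be\leq G\be$. If $\be$ belonged to $\cX$, Proposition~\ref{P.pointed} would give $\be\leq\be_c$. Then $u\geq u_{\be_c}$ and $F\geq F_c$, which is false. Hence
\begin{equation}\label{above}
\be(-\infty)>\pi/3\,.
\end{equation}

We claim that $r:=3\cos\be-jv$ is nonnegative. On any interval where $r<0$, the function $v$ is constant and so $r$ is increasing. Thus $r(t_0)<0$ would imply that $r<0$ and $v$ is constant on all of $(-\infty,t_0]$. On this half-line $p=\cos\be/v$ would be monotone and smaller than $j/3<2/3$. By Lemma~\ref{L.ext}(c), this contradicts~\eqref{above}.

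Now \eqref{modified} reduces to $u=u_\be$, so $\be=G\be$. The remaining assertions follow from~\eqref{above} and parts (b) and (d) of Lemma~\ref{L.G}.
\end{proof}

\begin{lemma}\label{L.nose}
The bubbles given by Proposition~\ref{P.round} satisfy $f(y)^2/y\to2R$ as $y\downarrow0$, for some $R\in(0,\infty)$.
\end{lemma}

\begin{proof}
Let $\theta:=\pi/2-\be$ and $\tilde\si:=\frac2\pi K\si$. By Lemma~\ref{L.ext}(b), $\si-\tilde\si$ is bounded and $\tilde\si'=1-\frac2\pi\theta$, which tends to $1$ at~$-\infty$. Therefore $\si\leq\frac56t+C$ and $u\leq Ce^{5t/2}$ for $t\leq0$. Since $J\sin\theta$ is increasing, $3J(t)\sin\theta(t)\leq u(t+1)$, so $\theta=O(e^{t/2})$. It follows that $\tilde\si(t)-t$ has a finite limit $c$ as $t\to-\infty$.

We now use the Wiener--Pitt Tauberian theorem~\cite[Theorem~221]{Ha} in the following form. If $k\in L^1(\RR)$ has a nowhere vanishing Fourier transform, $\varphi$ is bounded, $\varphi(t)+t$ is nondecreasing and $k*\varphi\to c\int k$ at $-\infty$, then $\varphi\to c$ at~$-\infty$. Take $\varphi(t):=\si(t)-t$ for $t\leq0$ and $\varphi(t):=\si(0)$ for $t>0$. The hypotheses hold because $\frac2\pi K\varphi=\tilde\si-t+o(1)$ at~$-\infty$. Hence $q\sim e^{c+t}$. Then $y=F^2q^2\sim F^2e^{2c+2t}$, while $x\sim\frac2\pi e^{t-c}$ by~\eqref{curve}.
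\end{proof}

\begin{prop}\label{P.cusp}
For $F>F_c$, equation~\eqref{reduced} has a solution with $\nu>0$ and $\cF(u)=F$. The associated bubble satisfies $f(y)\sim c\,(y-y_0)^{3/2}$ as $y\downarrow y_0$, for some $c>0$.
\end{prop}

\begin{proof}
For $\be\in\cX$ we have $\frac34\log(1+e^{2t})\leq u_\be\leq\frac32\log(1+e^{2t})$. Hence $\cF(\nu+u_\be)$ is continuous in $(\nu,\be)\in[0,\infty)\times\cX$. It is also strictly increasing in $\nu$ and at least $\sqrt{\nu/\pi}$. Consequently,
\[
\nu(\be):=\min\{\nu\geq0:\ \cF(\nu+u_\be)\geq F\}
\]
depends continuously on~$\be$. As in Lemma~\ref{L.G}(c), the map $\be\mapsto S\big(J/(\nu(\be)+u_\be)\big)$ sends $\cX$ continuously into a compact subset of~$\cX$, so it has a fixed point~$\be$. If $\nu(\be)=0$, then $\be=\be_c$ and $F_c\geq F$, which is false. Thus $\nu:=\nu(\be)$ is positive and $\cF(\nu+u_\be)=F$.

Here $0<p\leq J/\nu$, so $e^{-\tau}p(\tau)$ is integrable. In the formula
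\[
e^{-t}\be(t)=\int_\RR e^{\tau-t}k(\tau-t)\,e^{-\tau}p(\tau)\,d\tau\,,
\]
the region $|\tau-t|<1$ contributes $O(e^t)$, and outside it the factor $e^{\tau-t}k(\tau-t)$ is bounded. By dominated convergence, $e^{-t}\be(t)\to\frac2\pi\int e^{-\tau}p\,d\tau>0$ as $t\to-\infty$. Since $q(-\infty)>0$, \eqref{curve} shows that $x$ and $y-y_0$ are asymptotic to positive multiples of $e^{3t}$ and $e^{2t}$, respectively.
\end{proof}

All the pieces of the main result are now in place.

\begin{proof}[\bf Proof of Theorem~\ref{mainthm}]
By Propositions~\ref{P.reduced}, \ref{P.pointed}, \ref{P.round} and~\ref{P.cusp}, for each $F>0$ there is a bubble whose profile is smooth and strictly increasing on $(y_0,\infty)$. Lemma~\ref{L.comp} shows that it is unique and that $f$ is nonincreasing in~$F$. Statements (i), (ii) and (iii) follow from Lemma~\ref{L.nose}, Proposition~\ref{P.eta} and Proposition~\ref{P.cusp}, respectively. For $F\leq F_c$ the slope $f'=\tan\be$ is strictly decreasing, so the bubble is strictly convex. For $F>F_c$, convexity is excluded by~(iii).

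To prove continuity, let $F_n\to F>0$ and consider the corresponding solutions of~\eqref{reduced}. The functions $\si_n$ are locally uniformly bounded by~\eqref{uloc}, and hence so are their derivatives, since $0<\si_n'\leq J/u_n$. Along a subsequence, $u_n\to u>0$ and $\be_n\to\be=S(J/u)$, with $u'=3J\cos\be$ and $\cF(u)=F$. The limit solves~\eqref{reduced}, so it represents the unique bubble with Froude number~$F$. For each $t$ we have $y_n(t)=F_n^2q_n(t)^2\to y(t)$. Also $x_n(t)\to x(t)$, because $J/q_n\leq Ce^t$ for $t\leq0$ by Lemma~\ref{L.ext}(b). As the profiles are monotone, $f_n\to f$ pointwise.

Finally, we bound $F_c$ by means of the approximate solutions. Set
\[
F_-:=\frac{\sqrt{3/(4\pi)}}{1+5^{-1/2}}=0.3376\ldots\,,\qquad F_+:=\frac1{\sqrt{2\pi}}=0.3989\ldots
\]
By Lemma~\ref{L.approx} and~\eqref{defect}, the flow associated with the bounded function $u_{2,1/\sqrt5}$ has its apex at the origin and satisfies $q^2\leq y/F_-^2$. By Lemma~\ref{L.comp}, its profile is at most that of the bubble with $F=F_-$. This bubble therefore has $y_0=0$, so $F_-\leq F_c$.

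Likewise, the flow associated with the unbounded function $u_{1,1}$ satisfies $q^2\geq y/F_+^2$, and its profile is at most $\sqrt3\,y$ for $y\geq0$. By Lemma~\ref{L.comp}, the profile of the bubble with $F=F_+$ obeys the same bound. That bubble is thus not rounded, so $F_c\leq F_+$.
\end{proof}

\appendix

\section{Reconstruction of the flow}\label{S.app}

This appendix contains the passage from the strip $\Sigma$ to the physical plane.

\begin{proof}[Proof of Lemma~\ref{L.flow}]
The function $w=\phi-i\psi$ in~\eqref{wz} maps $\Sigma$ conformally onto $\Pi:=\{0<\psi<1\}$. The upper side of $\Sigma$ goes to $\{\psi=0,\ \phi>0\}$, with $d\phi=\frac2\pi J\,dt$. The negative and positive halves of the lower side go to $\{\psi=0,\ \phi<0\}$ and $\{\psi=1\}$. The limits $\ze\to0$, $t\to-\infty$ and $t\to\infty$ correspond to $\phi\to-\infty$, $w\to0$ and $\phi\to\infty$.

Define $z=y-ix$ on $\Pi$ by $dz/dw=e^{-\Om}$. By Lemma~\ref{L.ext}, $e^{-\Om}$ is continuous on $\overline\Pi\setminus\{0\}$ and is $O(|w|^{-1/2})$ near~$0$. So $z$ is continuous on~$\overline\Pi$, and we normalize it by $z(0)=y_0$. This gives~\eqref{curve}. Since $B=0$ on the lower side of~$\Sigma$, the function $x$ vanishes on $\{\psi=0,\ \phi\leq0\}$ and is constant on $\{\psi=1\}$. This constant is~$1$, because $dz/dw\to e^{-\Om(0)}=1$ as $\phi\to-\infty$.

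As $0\leq B<\pi/2$, we have
\[
\partial_\phi y=\partial_\psi x=e^{-\re\Om}\cos B>0\,.
\]
Hence $0<x<1$ on the curve~\eqref{curve}, and $y$ increases strictly from $-\infty$ along each line $\{\psi=\text{const}\}$. Let $y_1$ be its limit along $\{\psi=0\}$.

For large $\phi$, the image of the segment $\{\phi=\text{const}\}$ has length at most $C/q(\pi\phi/2)$, by Lemma~\ref{L.ext}(b) and~\eqref{uloc}. In particular, these lengths are bounded. If $u$ is bounded, the curve~\eqref{curve} has infinite length, and since $x$ is monotone and bounded on it, $y_1=\infty$. If $u$ is unbounded, the lengths of the segments tend to zero, so $x(t)\to1$ as $t\to\infty$. In both cases $y\to y_1$ along every line $\{\psi=\text{const}\}$.

It follows that $(y,\psi)$ are global coordinates on $\overline\Pi$, ranging over $(-\infty,y_1)\times[0,1]$. In these coordinates $\partial x/\partial\psi=e^{-\re\Om}/\cos B>0$. Let $f(y)$ be the value of $x$ at $\psi=0$, extended by $1$ for $y\geq y_1$. Then $z$ is a homeomorphism of $\overline\Pi$ onto $\{f(y)\leq x\leq1,\ y<y_1\}$ that is conformal in the interior. Thus $\psi$ is a harmonic function of $(x,y)$ with the boundary values in~\eqref{kin}, and $\partial_x\psi-i\partial_y\psi=e^\Om$.

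It only remains to check that $e^\Om$ has a limit at the apex. If $u(-\infty)=0$, it tends to $0$ by Lemma~\ref{L.ext}(b). Otherwise $p\to0$ and $\si$ has a finite limit at $-\infty$, so Lemma~\ref{L.ext}(c) applies.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ACF} H.W. Alt, L.A. Caffarelli, A. Friedman, Jet flows with gravity, J. Reine Angew. Math. 331 (1982) 58--103.

\bibitem{AFT} C.J. Amick, L.E. Fraenkel, J.F. Toland, On the Stokes conjecture for the wave of extreme form, Acta Math. 148 (1982) 193--214.

\bibitem{BC} G. Birkhoff, D. Carter, Rising plane bubbles, J. Math. Mech. 6 (1957) 769--779.

\bibitem{DG} J. Dahne, J. G\'omez-Serrano, Highest cusped waves for the Burgers--Hilbert equation, Arch. Ration. Mech. Anal. 247 (2023).

\bibitem{Da} P. Daripa, A computational study of rising plane Taylor bubbles, J. Comput. Phys. 157 (2000) 120--142.

\bibitem{DT} R.M. Davies, G.I. Taylor, The mechanics of large bubbles rising through extended liquids and through liquids in tubes, Proc. Roy. Soc. London A 200 (1950) 375--390.

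\bibitem{Du} D.T. Dumitrescu, Str\"omung an einer Luftblase im senkrechten Rohr, Z. Angew. Math. Mech. 23 (1943) 139--149.

\bibitem{EGV} A. Enciso, J. G\'omez-Serrano, B. Vergara, Convexity of Whitham's highest cusped wave, arXiv:1810.10935.

\bibitem{G1} P.R. Garabedian, On steady-state bubbles generated by Taylor instability, Proc. Roy. Soc. London A 241 (1957) 423--431.

\bibitem{G2} P.R. Garabedian, A remark about pointed bubbles, Comm. Pure Appl. Math. 38 (1985) 609--612.

\bibitem{Gi} D. Gilbarg, Uniqueness of axially symmetric flows with free boundaries, J. Rational Mech. Anal. 1 (1952) 309--320.

\bibitem{Ha} G.H. Hardy, \emph{Divergent series}, Clarendon Press, Oxford, 1949.

\bibitem{Mo} V. Modi, Comment on ``Bubbles rising in a tube and jets falling from a nozzle'', Phys. Fluids 28 (1985) 3432--3433.

\bibitem{PT} P.I. Plotnikov, J.F. Toland, Convexity of Stokes waves of extreme form, Arch. Ration. Mech. Anal. 171 (2004) 349--416.

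\bibitem{Se} J. Serrin, Uniqueness theorems for two free boundary problems, Amer. J. Math. 74 (1952) 492--506.

\bibitem{VB1} J.-M. Vanden-Broeck, Bubbles rising in a tube and jets falling from a nozzle, Phys. Fluids 27 (1984) 1090--1093.

\bibitem{VB2} J.-M. Vanden-Broeck, Pointed bubbles rising in a two-dimensional tube, Phys. Fluids 29 (1986) 1343--1344.

\bibitem{VW} E. Varvaruca, G.S. Weiss, Singularities of steady axisymmetric free surface flows with gravity, Comm. Pure Appl. Math. 67 (2014) 1263--1306.

\end{thebibliography}

\end{document}
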